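\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algorithmic}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\cE}{\mathcal E}
\newcommand{\E}{\mathbb E}
\newcommand{\MAcc}{\mathsf{MA}^{\mathrm{cc}}}
\newcommand{\MAdt}{\mathsf{MA}^{\mathrm{dt}}}
\newcommand{\NOR}{\mathrm{NOR}}
\newcommand{\dfc}{\mathrm{def}}

\title{A Lifting Theorem for Merlin--Arthur \\ Communication Complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In a Merlin--Arthur ($\mathsf{MA}$) protocol, two players receive an untrusted proof and check it by randomized communication.
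We prove a query-to-communication lifting theorem for this model.
Let $f$ be any partial Boolean function on $n$ bits, and let $G$ be the index gadget with pointers of $\Theta(\log n)$ bits.
A protocol for $f\circ G^n$ with a $w$-bit proof and $c$ bits of communication yields a query verifier for $f$ with a proof of $3w+O(\log n)$ bits.
The verifier makes $O((w+1)c/\log n)$ deterministic queries and then $O(c/\log n)$ random ones.
Up to logarithmic factors, the $\mathsf{MA}$ communication complexity of $f\circ G^n$ therefore lies between the $\mathsf{MA}$ query complexity of $f$ and its square root.
Both extremes occur, so the quadratic loss cannot be avoided.

The proof adapts the two-phase scheme that Wu, Yang and Yao introduced for hybrid classical-quantum protocols: reach a dense rectangle, then lift inside it.
Our main tool is a simulation of protocols on dense rectangles that is accurate in $\chi^2$-divergence and so preserves exponentially unlikely events.
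It also gives a strong direct product theorem for the randomized communication complexity of lifted partial functions.
\end{abstract}

\section{Introduction}

A \emph{Merlin--Arthur proof} is a single message from an untrusted prover, which a verifier checks with the help of random coins~\cite{Bab85}.
In the communication version, the verifier consists of two players, Alice and Bob, each of whom sees part of the input.
Upper and lower bounds in this model underlie results on algebrization~\cite{AW09}, annotated data streams~\cite{CCMT14}, proofs of proximity~\cite{GR18} and hardness of approximation in $\mathsf P$~\cite{ARW17}.

For many other models, communication lower bounds can be obtained from \emph{lifting theorems}.
Such a theorem converts any protocol for a composed function $f\circ G^n$ into a query algorithm of the same type for $f$, which is usually much easier to rule out.
Lifting theorems are known for deterministic~\cite{RM99,GPW18}, nondeterministic~\cite{GLMWZ16} and randomized~\cite{GPW20,CFKMP21} protocols, and for protocols with an $\mathsf{NP}$ oracle~\cite{GKPW19}.

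We know of no such theorem for Merlin--Arthur protocols, although they merely combine nondeterminism with randomness.
The general lower bound methods for them pass to a relaxed model, in which the proof is guessed and yes-inputs are accepted with exponentially small probability.
Moreover, the usual lossless form of lifting is false here.
Verifying that $n$ bits are all zero takes $\Omega(n)$ queries whatever the proof, yet set disjointness has an $\mathsf{MA}$ protocol of cost $\widetilde O(\sqrt n)$~\cite{AW09}.

This paper shows that $\mathsf{MA}$ lifting holds for every outer function, and that this quadratic speedup is the largest possible.

\subsection{Our results}

The gadget $G$ is the index function, in which Alice holds a pointer of $b=\Theta(\log n)$ bits and Bob holds a table of $2^b$ bits.
The outer function $f$ is an arbitrary partial Boolean function on $n$ bits.

\begin{theorem}[Informal]
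Suppose $f\circ G^n$ has a Merlin--Arthur protocol with a $w$-bit proof and $c$ bits of communication.
Then $f$ has a Merlin--Arthur query verifier with a proof of $3w+O(\log n)$ bits, which makes $O((w+1)c/b)$ deterministic queries followed by $O(c/b)$ random queries.
\end{theorem}

The proof length is preserved up to a constant factor and an additive $O(\log n)$.
The product of $w$ and $c$ appears only in the deterministic stage, so the random stage does not grow with the length of the proof.
Write $\MAcc$ and $\MAdt$ for the least sum of proof length and verification cost in the communication model and the query model.

\begin{theorem}[Informal]
For every partial function $f$,
$$\widetilde\Omega\Big(\sqrt{\MAdt(f)}\Big)\ \le\ \MAcc(f\circ G^n)\ \le\ \widetilde O\big(\MAdt(f)\big),$$
and each inequality is tight for some $f$.
\end{theorem}

Thus every super-polylogarithmic lower bound for $\mathsf{MA}$ query complexity, however it is proved, transfers to communication complexity.

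\bigskip

Both results rest on a simulation theorem that may be started from any dense rectangle and that respects small probabilities.

\begin{theorem}[Informal]
Let $R$ be a dense rectangle, and run a protocol of cost $C$ on a uniformly random input of $R$ that encodes $z$.
A decision tree with $O((C+\log(1/\eta))/b)$ queries to $z$ can sample the transcript up to small statistical distance, in such a way that every event of probability $\eta\ge2^{-n}$ keeps probability $\Omega(\eta^2)$.
\end{theorem}

In particular, lifting works for exponentially small success probabilities.
Combined with Drucker's theorem~\cite{Dru12}, this gives a strong direct product theorem for the randomized communication complexity of every lifted partial function (Corollary~\ref{cor:dpt}).

\subsection{Related works}

\paragraph{Merlin--Arthur communication.}
Klauck~\cite{Kla03} proved an $\Omega(\sqrt n)$ lower bound for set disjointness.
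He repeats the verifier $O(w)$ times, fixes the proof, and extracts a large rectangle that contains few no-inputs.
Aaronson and Wigderson~\cite{AW09} gave a nearly matching protocol, which extends to a trade-off between proof length and communication~\cite{CCMT14}.
The rectangle bound used by Klauck characterizes the class $\mathsf{SBP}$~\cite{GW16}.
G\"o\"os, Lovett, Meka, Watson and Zuckerman~\cite{GLMWZ16} proved a lifting theorem for $\mathsf{SBP}$ and showed that this class is strictly larger than $\mathsf{MA}$ in communication complexity.
Hence that bound does not characterize $\mathsf{MA}$, even up to polynomial factors.

A second approach lifts one-sided forms of approximate degree~\cite{GS10}.
Bun, Juvekar and King~\cite{BJK26} recently developed it further, for quantum proofs.
Two other recent works prove separations for particular functions.
Gavinsky~\cite{Gav26} gave a total function with an efficient quantum protocol and no efficient $\mathsf{MA}$ protocol.
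Watson~\cite{Wat26} separated $\mathsf{MA}$ from $\mathsf{NP}^{\mathsf{BPP}}$ by imitating a query argument inside the communication model.
None of these results converts an $\mathsf{MA}$ protocol into an $\mathsf{MA}$ query verifier.

\paragraph{Query-to-communication lifting.}
Our starting point is the work of Wu, Yang and Yao~\cite{WYY25} on protocols with a classical phase followed by a quantum phase.
They follow the first phase with a decision tree until they reach a dense rectangle.
They then show that the lifting argument for the second phase, in their case the approximate degree method of~\cite{She11}, works on every dense rectangle and not only on the whole domain.
We use the same division of labor, with a randomized verifier as the second phase.

Blockwise density is due to~\cite{GLMWZ16}.
Our simulation algorithm is that of G\"o\"os, Pitassi and Watson~\cite{GPW20}, and what we add is its analysis.
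The known analyses of randomized lifting~\cite{GPW20,CFKMP21} have an additive error that is inverse polynomial for gadgets of this size.
They say nothing about events of probability $2^{-w}$ when $w\gg\log n$.
The junta theorem of~\cite{GLMWZ16} does handle such events, but it produces nonnegative combinations of conjunctions and not decision trees.
Earlier direct product theorems for unrestricted randomized protocols include one that loses a factor of about $\sqrt k$ for $k$ copies~\cite{BRWY13}, and one in terms of the smooth rectangle bound~\cite{JY12}.

\subsection{Proof overview}

Fix a yes-input $z$ of $f$, and call the set of all $(x,y)$ with $G^n(x,y)=z$ the \emph{slice} of $z$.
Randomized lifting simulates a protocol on a random point of the slice.
The difficulty is that Merlin's proof may depend on all of $(x,y)$, as it does in the protocol of~\cite{AW09}.
A fixed proof $a$ may be convincing on only a $2^{-w}$ fraction of the slice, and that fraction need not be a rectangle.
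Let $p_a(x,y)$ be the probability that the players accept $a$.
We would like a dense rectangle on whose part of the slice $p_a$ is large on average.

A Merlin--Arthur protocol has no first phase that could lead to such a rectangle, so we create one.
The players run the verifier $k=O(w+1)$ times on the proof $a$.
Given a transcript in which most runs accept, $p_a$ is very likely to be large.
The reason is that a misleading transcript has probability $2^{-\Omega(k)}$, which is much less than $2^{-w}$.
Refining the rectangle of the transcript makes it dense, at the price of fixing $O(kc/b)$ bits of $z$.

Klauck's argument stops at a rectangle of this kind and discards the verifier.
We keep the verifier and run it again, with fresh coins, \emph{inside the rectangle}.
This is the second phase.
Since lifting works on every dense rectangle, a decision tree can estimate the average of $p_a$ over the part of the rectangle that encodes $z$.
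On a no-input, $p_a\le1/3$ on the whole slice.
The test is therefore sound for every dense rectangle consistent with $z$, no matter who chose it.

It remains to name a good rectangle with few bits.
Writing down the transcript would take $kc$ bits.
Instead, Merlin names the coins of a simulation that finds the rectangle.
This needs a simulation that reproduces events of probability about $2^{-w}$.
We obtain it by bounding the second moment of the likelihood ratio between the real and the simulated process.
That second moment turns out to be a probability in an experiment where Bob holds two independent inputs, and density makes this probability easy to compute.

\subsection{Discussion and open problems}

The theorem determines $\MAcc(f\circ G^n)$ up to the best possible polynomial.
We leave the following questions open.

\begin{enumerate}
\item Does the result extend to a quantum verifier with a classical proof?
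Approximate degree lifts on dense rectangles~\cite{WYY25}, which supplies a second phase.
Our first phase fails, because repeated quantum runs do not select a rectangle.
An extension would be a route to separating quantum from classical proofs in two-way communication; see~\cite{KP14} for the one-way case.

\item Can the index gadget be replaced by the inner product on $O(\log n)$ bits?
Our second moment bound uses the fact that only Alice's side has to be kept dense.

\item Which outer functions admit the quadratic speedup?
A query measure that equals $\MAcc(f\circ G^n)$ up to logarithmic factors would have to describe which deterministic computations can be checked with a short proof.
\end{enumerate}

\section{Preliminaries}

\paragraph{Notations.}
Logarithms are to base $2$.
For $J\subseteq[n]$, let $\bar J=[n]\setminus J$, and let $x_J$ be the restriction of $x$ to the coordinates in $J$.
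The notation $X\sim U$ means that $X$ is a uniformly random element of $U$.
Throughout, $n$ exceeds a large absolute constant, and all constants in asymptotic notation are absolute.

\paragraph{Basic Fourier analysis.}
For $A\subseteq J$ and $s\in\{0,1\}^J$, let $\chi_A(s)=(-1)^{\sum_{i\in A}s_i}$.
Norms of functions on a Boolean cube are taken under the uniform distribution.
We use the hypercontractive inequality in the following form~\cite[Theorem 9.21]{OD14}: if $\varphi$ is a real function of Fourier degree at most $d$ and $q\ge2$, then
\begin{equation}\label{eq:bonami}
\|\varphi\|_q\le(q-1)^{d/2}\|\varphi\|_2.
\end{equation}

\subsection{Protocols and decision trees}

A deterministic protocol is a binary tree.
At each inner node, a designated player sends one bit that depends on his or her input.
Leaves are labeled with outputs, and the cost is the depth of the tree.
A randomized protocol of cost $c$ is a distribution over deterministic protocols of cost at most $c$, so coins are public and free.
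Likewise, a randomized decision tree of depth $q$ is a distribution over deterministic decision trees of depth at most $q$.
We write $R(f)$ for the least depth of a randomized decision tree that computes $f$ with error at most $1/3$.

\subsection{Merlin--Arthur models}

\begin{definition}
A \emph{$(w,c)$-protocol} for a partial Boolean function $F$ is a family $(\Pi_a)_{a\in\{0,1\}^w}$ of randomized protocols of cost $c$, whose acceptance probabilities $p_a(x,y)$ satisfy the following.
\begin{itemize}
\item If $F(x,y)=1$, then $p_a(x,y)\ge2/3$ for some $a$.
\item If $F(x,y)=0$, then $p_a(x,y)\le1/3$ for every $a$.
\end{itemize}
$\MAcc(F)$ is the minimum of $w+c$ over all such families.
\end{definition}

\begin{definition}
A \emph{$(w,d,q)$-verifier} for a partial Boolean function $f$ is a family of query algorithms indexed by $\{0,1\}^w$ that satisfies the same two conditions.
Each algorithm is a deterministic decision tree of depth at most $d$, with a randomized decision tree of depth $q$ attached to each leaf.
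$\MAdt(f)$ is the minimum of $w+d+q$.
\end{definition}

Since $d=0$ is allowed, $\MAdt$ is the usual Merlin--Arthur query complexity.

\subsection{Composed functions}

Let $b=\lceil20\log n\rceil$ and $m=2^b$.
The index gadget $G:[m]\times\{0,1\}^m\to\{0,1\}$ is $G(x,y)=y_x$.
Alice's inputs form the set $\X=[m]^n$, and Bob's inputs form the set $\Y=(\{0,1\}^m)^n$.
For $J\subseteq[n]$, write $G^J(x,y)=(G(x_i,y_i))_{i\in J}$, and let $G^n=G^{[n]}$.
For $R\subseteq\X\times\Y$ and $z\in\{0,1\}^n$, put
$$R_z=\{(x,y)\in R:G^n(x,y)=z\}.$$

\begin{definition}[Block-wise density~\cite{GLMWZ16}]
A random variable $X\in[m]^J$ is \emph{$\delta$-dense} if $\Pr[X_I=\alpha]\le m^{-\delta|I|}$ for all $I\subseteq J$ and $\alpha\in[m]^I$.
\end{definition}

The \emph{deficiency} of a nonempty set $V\subseteq\Y$ is $\dfc(V)=\log(|\Y|/|V|)$.

\begin{definition}[Density of rectangles]
Let $J\subseteq[n]$ and $z\in\{0,1\}^n$.
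A nonempty rectangle $R=U\times V$ is \emph{$(\delta,D)$-dense on $(J,z)$} if
\begin{itemize}
\item $G^{\bar J}(x,y)=z_{\bar J}$ for all $(x,y)\in R$;
\item $X_J$ is $\delta$-dense, where $X\sim U$;
\item $\dfc(V)\le D$.
\end{itemize}
\end{definition}

This condition depends on $z$ only through $z_{\bar J}$.
On a dense rectangle the remaining gadget outputs are almost uniform~\cite{GPW20}.
We need a version of this fact with two inputs for Bob.
Let $\varepsilon=n^{-3}$.

\begin{lemma}\label{lem:uniform}
Let $R=U\times V$ be $(0.8,2n^3)$-dense on $(J,z)$.
Let $X\sim U$ and $Y,Y'\sim V$ be independent.
Then for all $s,s'\in\{0,1\}^J$,
$$\Pr\big[G^J(X,Y)=s\text{ and }G^J(X,Y')=s'\big]\in(1\pm\varepsilon)\,4^{-|J|}.$$
In particular, $|R_z|\in(1\pm\varepsilon)\,2^{-|J|}|R|$.
\end{lemma}

We also use the density-restoring partition of~\cite{GPW20}.

\begin{proposition}\label{prop:partition}
Let $W\subseteq\X$ be nonempty, $J\subseteq[n]$ and $0<\delta\le1$.
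There is a partition $W=W_1\uplus W_2\uplus\cdots$ into nonempty pieces, with sets $I_j\subseteq J$ and values $\alpha_j\in[m]^{I_j}$, such that for every $j$:
\begin{itemize}
\item $x_{I_j}=\alpha_j$ for all $x\in W_j$;
\item $|W_j|\ge m^{-\delta|I_j|}\,|W_{\ge j}|$, where $W_{\ge j}=W_j\cup W_{j+1}\cup\cdots$;
\item $X_{J\setminus I_j}$ is $\delta$-dense, where $X\sim W_j$.
\end{itemize}
\end{proposition}

Appendix~\ref{sec:appendix} proves both statements.

\section{Randomized Simulation on Dense Rectangles}\label{sec:simulation}

Algorithm~\ref{alg:sim} is the simulation of~\cite{GPW20}, started from a given rectangle $R_0$.
It walks down a protocol tree and chooses each message as if the input were uniform in the current rectangle.
It queries $z$ only on coordinates where Alice's pointer becomes fixed.

\begin{algorithm}[ht]
\caption{Simulating a deterministic protocol $\Pi$ from $(R_0,J_0)$ with parameter $\delta$}
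\label{alg:sim}
\begin{algorithmic}[1]
\STATE Write $R_0=U_0\times V_0$. Set $(U,V,J)\gets(U_0,V_0,J_0)$, and let $v$ be the root of $\Pi$.
\WHILE{$v$ is not a leaf}
\IF{Alice speaks at $v$}
\STATE For $\beta\in\{0,1\}$, let $W^\beta$ be the set of $x\in U$ on which she sends $\beta$.
\STATE Split each nonempty $W^\beta$ into pieces $W^\beta_j$ by Proposition~\ref{prop:partition}, applied with $J$ and $\delta$.
\STATE Choose $(\beta,j)$ with probability $|W^\beta_j|/|U|$. Let $I,\alpha$ be the set and value of that piece.
\STATE Query $z_I$.
\STATE $U\gets W^\beta_j$, \quad $V\gets\{y\in V:G(\alpha_i,y_i)=z_i\text{ for all }i\in I\}$, \quad $J\gets J\setminus I$.
\ELSE
\STATE For $\beta\in\{0,1\}$, let $V^\beta$ be the set of $y\in V$ on which Bob sends $\beta$.
\STATE Choose $\beta$ with probability $|V^\beta|/|V|$, and set $V\gets V^\beta$.
\ENDIF
\STATE Move $v$ to its child $\beta$. If $|V|<2^{-n^3}|V_0|$, \textbf{abort}.
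\ENDWHILE
\STATE Output $(U\times V,J,v)$.
\end{algorithmic}
\end{algorithm}

Fix $z$, and suppose that $(R_0)_z$ is nonempty.
A \emph{run} $\omega$ is a sequence of choices, of positive probability, that leads to an output or to an abort.
It is \emph{complete} if it leads to an output.
Let $R(\omega)$ be its last rectangle, and let $\sigma(\omega)$ be its probability.

An input $(x,y)\in(R_0)_z$ also determines a run: at every step, choose the piece that contains $x$ or $y$.
Since $G^n(x,y)=z$, the restriction of $V$ after a query never removes $y$.
So $(x,y)$ lies in the last rectangle of this run.
Distinct runs have disjoint last rectangles, and hence the sets $R(\omega)_z$ partition $(R_0)_z$.
The run determined by a uniformly random input of $(R_0)_z$ therefore has distribution
$$\tau(\omega)=\frac{|R(\omega)_z|}{|(R_0)_z|}.$$
We think of $\tau$ as the real process and of $\sigma$ as the simulated one.

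\begin{theorem}\label{thm:sim}
Let $\delta\in\{0.8,0.9\}$, let $\Pi$ have cost at most $C\le n^2$, and let $R_0=U_0\times V_0$ be $(\delta+0.1,n^3)$-dense on $(J_0,z)$.
Then Algorithm~\ref{alg:sim} has the following properties.
\begin{enumerate}
\item If it outputs $(R,J,v)$, then $R$ is $(\delta,\dfc(V_0)+n^3)$-dense on $(J,z)$, every input in $R$ leads $\Pi$ to the leaf $v$, and the queried coordinates are $J_0\setminus J$.
\item $\tau(\mathrm{abort})\le2^{-n^2}$, and every set $\cE$ of complete runs satisfies
$$\sigma(\cE)\ge\tau(\cE)^2/2\qquad\text{and}\qquad|\sigma(\cE)-\tau(\cE)|\le2/\sqrt n.$$
\item For every $t\ge0$, it makes more than $20(2C+t)/b$ queries with probability at most $2^{-t}$.
\end{enumerate}
\end{theorem}

The bound on the number of queries does not depend on how small $R_0$ is.
This is why the random stage of our verifier does not grow with the proof length.

\begin{proof}
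Until the algorithm aborts, $U\times V$ is $(\delta,\dfc(V_0)+n^3)$-dense on $(J,z)$.
Indeed, this holds at the start.
A step of Bob leaves $U$ and $J$ unchanged.
A step of Alice makes $G^I$ equal to $z_I$ on the new rectangle, and it restores density by Proposition~\ref{prop:partition}.
The abort rule bounds the deficiency.
The rest of Item 1 holds by construction.
In particular, Lemma~\ref{lem:uniform} applies to every state that has not aborted.

The other two items follow from three lemmas.

\begin{lemma}\label{lem:abort}
$\tau(\mathrm{abort})\le2^{-n^2}$.
\end{lemma}

\begin{lemma}\label{lem:second}
$\sum_{\omega\text{ complete}}\tau(\omega)^2/\sigma(\omega)\le1+3/n$.
\end{lemma}

\begin{lemma}\label{lem:queries}
The number $Q$ of queries satisfies $\E_\sigma\big[2^{bQ/20}\big]\le4^C$.
\end{lemma}

By the Cauchy--Schwarz inequality and Lemma~\ref{lem:second}, we have $\tau(\cE)^2\le(1+3/n)\,\sigma(\cE)\le2\sigma(\cE)$.
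Similarly, with all sums taken over complete runs,
$$\Big(\sum|\tau-\sigma|\Big)^2\le\sum\frac{(\tau-\sigma)^2}\sigma=\sum\frac{\tau^2}\sigma-2\sum\tau+\sum\sigma\le1+\frac3n-2\big(1-2^{-n^2}\big)+1\le\frac4n.$$
This proves Item 2.
Item 3 follows from Lemma~\ref{lem:queries} by Markov's inequality.
\end{proof}

We now prove the three lemmas.

\begin{proof}[Proof of Lemma~\ref{lem:abort}]
An aborted run has $|R(\omega)|\le2^{-n^3}|R_0|$.
Lemma~\ref{lem:uniform} gives $|(R_0)_z|\ge2^{-n-1}|R_0|$, so $\tau(\omega)\le2^{-n^3+n+1}$.
A run is determined by any element of its last set $U$ together with the bits sent by Bob.
So there are at most $m^n2^C$ runs, and $\tau(\mathrm{abort})\le2^{bn+n^2-n^3+n+1}\le2^{-n^2}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:second}]
Let $\theta=(1+\varepsilon)/(1-\varepsilon)$.
Give a step from $(U,V,J)$ to $(U',V',J')$ the weight
$$\gamma=\begin{cases}2^{|J|-|J'|}\,|V'|/|V|&\text{if Alice speaks,}\\1&\text{if Bob speaks.}\end{cases}$$
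The probability of the step is $|U'|/|U|$ in the first case and $|V'|/|V|$ in the second.
In both cases, probability times weight equals $2^{|J|-|J'|}\,|U'||V'|/(|U||V|)$.

Let $\omega$ be a complete run with output $(R,J,v)$, and let $\Gamma(\omega)$ be the product of its weights.
Telescoping gives $\sigma(\omega)\Gamma(\omega)=2^{|J_0|-|J|}|R|/|R_0|$.
Applying Lemma~\ref{lem:uniform} to $R$ and to $R_0$, we get
\begin{equation}\label{eq:ratio}
\tau(\omega)=\frac{|R_z|}{|(R_0)_z|}\le\theta\,\sigma(\omega)\,\Gamma(\omega).
\end{equation}

Next we claim that from any state $(U,V,J)$ that has not aborted,
\begin{equation}\label{eq:step}
\sum_{\text{steps that do not abort}}\Pr[\text{step}]\cdot\gamma^2\le\theta.
\end{equation}
This is clear when Bob speaks, so suppose Alice speaks.
Let $X\sim U$ and $Y,Y'\sim V$ be independent, and let $\mathcal A$ be the event that $G^J(X,Y)=G^J(X,Y')=z_J$.
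By Lemma~\ref{lem:uniform}, $\Pr[\mathcal A]\le(1+\varepsilon)4^{-|J|}$.

Consider a step to $(U',V',J')$ that does not abort.
The event that $X\in U'$ and $Y,Y'\in V'$ has probability $(|U'|/|U|)(|V'|/|V|)^2$, and these events are disjoint for distinct steps.
Conditioned on this event, the three variables are independent and uniform on $U'$, $V'$ and $V'$.
The equations defining $\mathcal A$ then hold automatically on $J\setminus J'$.
By Lemma~\ref{lem:uniform} for $U'\times V'$, they hold on $J'$ with probability at least $(1-\varepsilon)4^{-|J'|}$.
Therefore
$$(1+\varepsilon)\,4^{-|J|}\ \ge\sum_{\text{steps that do not abort}}\frac{|U'|}{|U|}\Big(\frac{|V'|}{|V|}\Big)^2(1-\varepsilon)\,4^{-|J'|},$$
which is \eqref{eq:step}.

Every run has at most $C$ steps.
Induction on the number of remaining steps turns \eqref{eq:step} into $\sum_{\omega\text{ complete}}\sigma(\omega)\Gamma(\omega)^2\le\theta^C$.
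Together with \eqref{eq:ratio}, this bounds the sum in the lemma by $\theta^{C+2}$.
Since $C\le n^2$ and $\varepsilon=n^{-3}$, we have $\theta^{C+2}\le1+3/n$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:queries}]
For a step of Alice from $U$ that chooses $(\beta,j)$, let $\pi=\pi_{\beta,j}=|W^\beta_{\ge j}|/|U|$.
By Proposition~\ref{prop:partition}, the step multiplies $|U|$ by at least $m^{-\delta|I|}\pi$.
So at the end of any run with $Q$ queries,
$$|U|\ge m^{-\delta Q}\,|U_0|\prod\pi,$$
where the product is over Alice's steps.
On the other hand, all elements of the last set $U$ agree on the $Q$ queried coordinates, and these lie in $J_0$.
The density of $R_0$ gives $|U|\le m^{-(\delta+0.1)Q}|U_0|$.
Comparing the two bounds and taking square roots,
\begin{equation}\label{eq:potential}
m^{Q/20}\le\prod\pi^{-1/2}.
\end{equation}

The piece $(\beta,j)$ is chosen with probability $\pi_{\beta,j}-\pi_{\beta,j+1}$, where $\pi_{\beta,j+1}=0$ for the last piece.
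Given the current state,
$$\E\big[\pi^{-1/2}\big]=\sum_{\beta,j}\frac{\pi_{\beta,j}-\pi_{\beta,j+1}}{\sqrt{\pi_{\beta,j}}}\le\sum_{\beta\in\{0,1\}}\int_0^{|W^\beta|/|U|}\frac{du}{\sqrt u}\le4.$$
There are at most $C$ steps, so the right side of \eqref{eq:potential} has expectation at most $4^C$.
\end{proof}

The \emph{$t$-truncated simulation} is Algorithm~\ref{alg:sim} modified to abort whenever its next queries would bring the total above $20(2C+t)/b$.
It is a randomized decision tree of at most that depth.
Its outputs satisfy Item 1 of Theorem~\ref{thm:sim} for every choice of its coins.
By Item 3, truncation lowers the probability of any set of complete runs by at most $2^{-t}$.

\section{Decision Trees Yielding Dense Rectangles}\label{sec:trees}

Throughout this section, $(\Pi_a)$ is a $(w,c)$-protocol for $f\circ G^n$ with $c\ge1$.
We set $k=500(w+10)$ and assume that $kc\le n^2$.
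For a rectangle $R$ with $R_z\ne\emptyset$, let
$$P_a(R,z)=\E_{(x,y)\sim R_z}\big[p_a(x,y)\big].$$
The next lemma is our first phase.
It provides a short list of decision trees, one of which leads any given yes-input to a dense rectangle where some proof is convincing on average.

\begin{lemma}\label{lem:trees}
Let $K=n\,2^{2w+6}$.
There are deterministic decision trees $T_{a,j}$, for $a\in\{0,1\}^w$ and $j\in[K]$, each of depth at most $60kc/b$, with the following properties.
\begin{enumerate}
\item On any $z\in\{0,1\}^n$, the tree $T_{a,j}$ either aborts or outputs a pair $(R,J)$ such that $R$ is $(0.9,n^3)$-dense on $(J,z)$.
\item If $f(z)=1$, then some $T_{a,j}$ outputs on $z$ a pair $(R,J)$ with $P_a(R,z)\ge0.6$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a proof $a$, let $r$ be a sequence of $k$ deterministic protocols drawn independently from $\Pi_a$.
Let $\Pi_{a,r}$ run them one after another.
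It has cost at most $kc$, and its leaf records all $k$ answers.
We simulate it with $R_0=\X\times\Y$, $J_0=[n]$ and $\delta=0.9$.
Theorem~\ref{thm:sim} applies, since $R_0$ is $(1,0)$-dense on $([n],z)$ for every $z$.

Define a random deterministic tree $T_a$ as follows: draw $r$, and then fix at random all coins of the $(2w+6)$-truncated simulation of $\Pi_{a,r}$.
Its depth is at most $20(2kc+2w+6)/b\le60kc/b$.
It always satisfies Item 1, by Item 1 of Theorem~\ref{thm:sim}.

Fix $z$ with $f(z)=1$.
Every input in the slice of $z$ has a convincing proof.
So we can choose $a=a(z)$ such that $p_a\ge2/3$ on at least a $2^{-w}$ fraction of the slice.
Write $\sigma_r$ and $\tau_r$ for the simulated and the real distribution of runs for $\Pi_{a,r}$.
Call a complete run $\omega$ \emph{good} if $P_a(R(\omega),z)\ge0.6$.

\begin{proposition}\label{prop:good}
$\E_r[\tau_r(\mathrm{good})]\ge2^{-w-2}$.
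\end{proposition}

We first finish the proof of the lemma.
By Item 2 of Theorem~\ref{thm:sim} and convexity,
$$\E_r[\sigma_r(\mathrm{good})]\ge\tfrac12\,\E_r\big[\tau_r(\mathrm{good})^2\big]\ge2^{-2w-5}.$$
Truncation loses at most $2^{-2w-6}$.
So with probability at least $2^{-2w-6}$, the tree $T_a$ outputs on $z$ a pair $(R,J)$ with $P_a(R,z)\ge0.6$.

We now sample a list of trees, as in Newman's argument~\cite{New91}.
For every $a$, let $T_{a,1},\dots,T_{a,K}$ be independent copies of $T_a$.
The probability that all $K$ trees for $a(z)$ fail on $z$ is at most $(1-2^{-2w-6})^K\le e^{-n}$.
There are at most $2^n$ inputs $z$, so some choice of the trees satisfies Item 2.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:good}]
Draw $(x,y)$ uniformly from the slice of $z$, and draw $r$ independently.
Let $\omega$ be the run determined by $(x,y)$.
Given $r$, it has distribution $\tau_r$.
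Given $r$ and $\omega$, the input is uniform on $R(\omega)_z$.

Let $\mathcal B$ be the event that at least $0.64k$ of the $k$ protocols accept $(x,y)$.
For a fixed input, the $k$ answers are independent, and each is an acceptance with probability $p_a(x,y)$.
By Hoeffding's inequality, $\mathcal B$ has probability at least $1/2$ when $p_a(x,y)\ge2/3$.
It has probability at most $e^{-2k(0.03)^2}\le2^{-w-10}$ when $p_a(x,y)\le0.61$.
Hence
\begin{equation}\label{eq:hoeffding}
\Pr[\mathcal B]\ge2^{-w-1}\qquad\text{and}\qquad\Pr[\mathcal B\text{ and }p_a(x,y)\le0.61]\le2^{-w-10}.
\end{equation}

If $\omega$ is complete, then $r$ and $\omega$ determine whether $\mathcal B$ holds.
If $\omega$ is complete and not good, then $p_a\le0.61$ on more than a $1/61$ fraction of $R(\omega)_z$, since otherwise the average would be at least $0.61\cdot\frac{60}{61}=0.6$.
With \eqref{eq:hoeffding}, these two facts give
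$$\Pr[\mathcal B\text{ holds, and }\omega\text{ is complete and not good}]\le61\cdot2^{-w-10}\le2^{-w-4}.$$
The run aborts with probability at most $2^{-n^2}\le2^{-w-4}$, where we used $k\le n^2$.
So $\omega$ is good with probability at least $2^{-w-1}-2\cdot2^{-w-4}\ge2^{-w-2}$.
\end{proof}

\section{Lifting Theorem for Merlin--Arthur Communication}

We now put the two phases together.
Merlin names one of the trees from Section~\ref{sec:trees}.
Arthur follows it to a dense rectangle, and there he simulates the original verifier.

\begin{theorem}\label{thm:main}
Let $f$ be a partial Boolean function on $n$ bits, and let $c\ge1$.
If $f\circ G^n$ has a $(w,c)$-protocol, then $f$ has a $(w',d,q)$-verifier with
$$w'\le3w+\lceil\log n\rceil+6,\qquad d=O\Big(\frac{(w+1)c}b\Big),\qquad q=O\Big(\frac cb\Big).$$
\end{theorem}

\begin{proof}
Let $k=500(w+10)$.
If $kc>n^2$, then $n\le kc/b$, and the verifier can read all of $z$ deterministically.
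So assume $kc\le n^2$, and take the trees of Lemma~\ref{lem:trees}.

A proof is a pair $(a,j)\in\{0,1\}^w\times[K]$, which can be written with $3w+\lceil\log n\rceil+6$ bits.
The verifier rejects strings that encode no pair.
Otherwise it runs $T_{a,j}$ on $z$, and it rejects if the tree aborts.
This is the deterministic stage, and it ends with a rectangle $R$ that is $(0.9,n^3)$-dense on $(J,z)$.

The random stage consists of $100$ independent trials.
A trial draws a deterministic protocol $\Pi$ from $\Pi_a$.
It then runs the $7$-truncated simulation of $\Pi$ from $(R,J)$ with $\delta=0.8$.
The trial succeeds if the simulation outputs an accepting leaf.
The verifier accepts if at least $47$ trials succeed.
This stage makes at most $100\cdot20(2c+7)/b=O(c/b)$ queries.

Fix $\Pi$, and let $\cE$ be the set of complete runs that end at an accepting leaf.
The fraction of $R_z$ that $\Pi$ accepts lies between $\tau(\cE)$ and $\tau(\cE)+\tau(\mathrm{abort})$.
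By Theorem~\ref{thm:sim}, the success probability of the trial differs from this fraction by at most $2^{-n^2}+2/\sqrt n+2^{-7}\le0.01$.
Averaging over $\Pi$, we obtain
\begin{equation}\label{eq:trial}
\big|\Pr[\text{a trial succeeds}]-P_a(R,z)\big|\le0.01.
\end{equation}

Suppose $f(z)=1$.
Lemma~\ref{lem:trees} provides a proof $(a,j)$ with $P_a(R,z)\ge0.6$, and each trial then succeeds with probability at least $0.59$.

Suppose $f(z)=0$, and let $(a,j)$ be any proof whose tree does not abort.
Every point of $R_z$ is a no-input of $f\circ G^n$, so $P_a(R,z)\le1/3$.
By \eqref{eq:trial}, each trial succeeds with probability at most $0.35$.

In both cases, Hoeffding's inequality bounds the error by $e^{-200(0.12)^2}<1/3$.
\end{proof}

\begin{corollary}\label{cor:poly}
Let $f$ be a partial Boolean function on $n$ bits, and let $M=\MAcc(f\circ G^n)$.
Then
$$\MAdt(f)=O\Big(\frac{M^2}{\log n}+\log n\Big)\qquad\text{and}\qquad M=O\big(\MAdt(f)\log n\big).$$
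\end{corollary}

\begin{proof}
Theorem~\ref{thm:main} gives $\MAdt(f)=O(M+b+(M+1)^2/b)$, and $M\le b+M^2/b$.
For the second bound, the players answer each query of a verifier by exchanging $b+1$ bits.
\end{proof}

One family of functions shows that neither bound can be improved by more than logarithmic factors.
For $1\le h\le n/2$, let $\NOR_{n,h}(z)$ be $1$ if $z=0^n$, and $0$ if $z$ has at least $h$ ones.
The upper bound we need is the protocol of~\cite{AW09,CCMT14}, adapted to our gadget in Appendix~\ref{sec:appendix}.

\begin{proposition}\label{prop:aw}
For every $u\in[n]$, the function $\NOR_{n,1}\circ G^n$ has a $(w,c)$-protocol with $w=O(u\log^2n)$ and $c=O(\lceil n/u\rceil\log^2n)$.
\end{proposition}

\begin{corollary}\label{cor:tight}
We have $\MAdt(\NOR_{n,h})=\Theta(n/h)$, and every $(w,c)$-protocol for $\NOR_{n,h}\circ G^n$ has $c=\Omega(n\log n/(w+h))$.
Consequently:
\begin{itemize}
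\item for $h=1$, the query complexity is $\Theta(n)$ and the communication complexity is $\widetilde\Theta(\sqrt n)$;
\item for $h=\lceil n^{2/3}\rceil$, the query complexity is $\Theta(n^{1/3})$ and the communication complexity is $\Theta(n^{1/3}\log n)$.
\end{itemize}
\end{corollary}

\begin{proof}
Sampling $O(n/h)$ coordinates computes $\NOR_{n,h}$ without a proof.
For the lower bound, consider a $(w',d,q)$-verifier with $d\le n/2$, and fix a proof that it accepts on $0^n$.
Place $h$ ones at random among the coordinates that the deterministic stage does not read on $0^n$.
Each coordinate becomes a one with probability at most $2h/n$.
So the average acceptance probability drops by at most $2hq/n$, and soundness forces $q\ge n/(6h)$.

Every verifier therefore has $d>n/2$ or $q\ge n/(6h)$, which gives the query bound.
By Theorem~\ref{thm:main}, every protocol has $(w+1)c=\Omega(nb)$ or $c=\Omega(nb/h)$, which gives the trade-off.
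The upper bounds in the two items come from Proposition~\ref{prop:aw} with $u=\lceil\sqrt n\rceil$ and from Corollary~\ref{cor:poly}.
\end{proof}

Proposition~\ref{prop:aw} also shows that the product of $w$ and $c$ in Theorem~\ref{thm:main} is necessary, up to logarithmic factors, along the whole trade-off curve.

\bigskip

We end with a consequence of Theorem~\ref{thm:sim} that does not involve Merlin.

\begin{theorem}\label{thm:small}
Let $\mathcal S$ be a search problem on $n$-bit inputs, and let $2^{-n}\le\eta\le1$.
Suppose a randomized protocol of cost $C$ solves $\mathcal S\circ G^n$ with probability at least $\eta$ on every valid input.
Then a randomized decision tree of depth at most $20(2C+2\log(1/\eta)+4)/b$ solves $\mathcal S$ with probability at least $\eta^2/16$ on every valid input.
\end{theorem}

\begin{proof}
If $C>n^2$, the tree can read all of $z$.
Otherwise it draws a deterministic protocol $\Pi$ from the given one.
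It runs the $t$-truncated simulation of $\Pi$ from $(\X\times\Y,[n])$, with $\delta=0.9$ and $t=2\log(1/\eta)+4$, and it returns the label of the leaf it reaches.

Let $\cE$ be the set of complete runs whose label is correct for $z$.
Then $\E_\Pi[\tau(\cE)]\ge\eta-2^{-n^2}\ge\eta/2$.
By Theorem~\ref{thm:sim} and convexity, $\E_\Pi[\sigma(\cE)]\ge\eta^2/8$.
Truncation loses at most $2^{-t}=\eta^2/16$.
\end{proof}

Drucker~\cite{Dru12} proved the following, for any Boolean function $f$ and input distribution $\mu$.
Suppose every $T$-query algorithm computes $f$ under $\mu$ with probability at most $1-\epsilon$.
Then every algorithm with at most $\epsilon Tk$ queries computes $k$ independent instances with probability at most $(2^\epsilon(1-\epsilon))^k$.

\begin{corollary}\label{cor:dpt}
Let $f$ be a partial Boolean function on $\ell$ bits with $R(f)\ge2$, let $k\ge40$, and let $G$ be the gadget for $n=k\ell$.
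Every randomized protocol that computes $k$ copies of $f\circ G^\ell$ with probability at least $0.96^k$ on every valid input has cost $\Omega(k\cdot R(f)\cdot b)$.
\end{corollary}

A single copy costs $O(R(f)\cdot b)$ bits, so this is a strong direct product theorem.
Note that the size of the gadget grows polynomially with $k$.

\begin{proof}
Let $T=R(f)-1\ge R(f)/2$.
By the minimax theorem, there is a distribution on the domain of $f$ under which every $T$-query algorithm succeeds with probability at most $2/3$.
Drucker's theorem with $\epsilon=1/3$ bounds the success probability of $kT/3$ queries on $k$ instances by $0.84^k$.

Let $C$ be the cost of the protocol, and apply Theorem~\ref{thm:small} with $\eta=0.96^k$.
For $k\ge40$, we have $\eta^2/16>0.84^k$ and $2\log(1/\eta)+4\le k/3$.
The resulting tree must have depth more than $kT/3$, so $20(2C+k/3)/b>kR(f)/6$.
Since $b$ is large, $C=\Omega(kR(f)b)$.
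\end{proof}

\begin{thebibliography}{GLMWZ16}
\small

\bibitem[ARW17]{ARW17}
A.~Abboud, A.~Rubinstein, and R.~Williams.
Distributed PCP theorems for hardness of approximation in P.
In \emph{FOCS}, 2017.

\bibitem[AW09]{AW09}
S.~Aaronson and A.~Wigderson.
Algebrization: A new barrier in complexity theory.
\emph{ACM Trans. Comput. Theory}, 1(1), 2009.

\bibitem[Bab85]{Bab85}
L.~Babai.
Trading group theory for randomness.
In \emph{STOC}, 1985.

\bibitem[BJK26]{BJK26}
M.~Bun, M.~Juvekar, and S.~King.
QMA lower bounds for batch verification via approximate degree.
arXiv:2607.08888, 2026.

\bibitem[BRWY13]{BRWY13}
M.~Braverman, A.~Rao, O.~Weinstein, and A.~Yehudayoff.
Direct products in communication complexity.
In \emph{FOCS}, 2013.

\bibitem[CCMT14]{CCMT14}
A.~Chakrabarti, G.~Cormode, A.~McGregor, and J.~Thaler.
Annotations in data streams.
\emph{ACM Trans. Algorithms}, 11(1), 2014.

\bibitem[CFKMP21]{CFKMP21}
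A.~Chattopadhyay, Y.~Filmus, S.~Koroth, O.~Meir, and T.~Pitassi.
Query-to-communication lifting using low-discrepancy gadgets.
\emph{SIAM J. Comput.}, 50(1), 2021.

\bibitem[Dru12]{Dru12}
A.~Drucker.
Improved direct product theorems for randomized query complexity.
\emph{Comput. Complexity}, 21(2), 2012.

\bibitem[Gav26]{Gav26}
D.~Gavinsky.
$\mathsf{BQP}^{\mathrm{cc}}$ is not contained in $\mathsf{MA}^{\mathrm{cc}}$.
arXiv:2610.24742, 2026.

\bibitem[GKPW19]{GKPW19}
M.~G\"o\"os, P.~Kamath, T.~Pitassi, and T.~Watson.
Query-to-communication lifting for $\mathsf P^{\mathsf{NP}}$.
\emph{Comput. Complexity}, 28(1), 2019.

\bibitem[GLMWZ16]{GLMWZ16}
M.~G\"o\"os, S.~Lovett, R.~Meka, T.~Watson, and D.~Zuckerman.
Rectangles are nonnegative juntas.
\emph{SIAM J. Comput.}, 45(5), 2016.

\bibitem[GPW18]{GPW18}
M.~G\"o\"os, T.~Pitassi, and T.~Watson.
Deterministic communication vs.\ partition number.
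\emph{SIAM J. Comput.}, 47(6), 2018.

\bibitem[GPW20]{GPW20}
M.~G\"o\"os, T.~Pitassi, and T.~Watson.
Query-to-communication lifting for BPP.
\emph{SIAM J. Comput.}, 49(4), 2020.

\bibitem[GR18]{GR18}
T.~Gur and R.~D. Rothblum.
Non-interactive proofs of proximity.
\emph{Comput. Complexity}, 27(1), 2018.

\bibitem[GS10]{GS10}
D.~Gavinsky and A.~A. Sherstov.
A separation of NP and coNP in multiparty communication complexity.
\emph{Theory Comput.}, 6, 2010.

\bibitem[GW16]{GW16}
M.~G\"o\"os and T.~Watson.
Communication complexity of set-disjointness for all probabilities.
\emph{Theory Comput.}, 12, 2016.

\bibitem[JY12]{JY12}
R.~Jain and P.~Yao.
A strong direct product theorem in terms of the smooth rectangle bound.
arXiv:1209.0263, 2012.

\bibitem[Kla03]{Kla03}
H.~Klauck.
Rectangle size bounds and threshold covers in communication complexity.
In \emph{CCC}, 2003.

\bibitem[KP14]{KP14}
H.~Klauck and S.~Podder.
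Two results about quantum messages.
In \emph{MFCS}, 2014.

\bibitem[New91]{New91}
I.~Newman.
Private vs.\ common random bits in communication complexity.
\emph{Inform. Process. Lett.}, 39(2), 1991.

\bibitem[O'D14]{OD14}
R.~O'Donnell.
\emph{Analysis of Boolean Functions}.
Cambridge University Press, 2014.

\bibitem[RM99]{RM99}
R.~Raz and P.~McKenzie.
Separation of the monotone NC hierarchy.
\emph{Combinatorica}, 19(3), 1999.

\bibitem[She11]{She11}
A.~A. Sherstov.
The pattern matrix method.
\emph{SIAM J. Comput.}, 40(6), 2011.

\bibitem[Wat26]{Wat26}
T.~Watson.
Pseudodeterminism and $\mathsf{MA}\ne\mathsf{NP}^{\mathsf{BPP}}$ in communication complexity.
arXiv:2608.26425, 2026.

\bibitem[WYY25]{WYY25}
X.~Wu, G.~Yang, and P.~Yao.
A lifting theorem for hybrid classical-quantum communication complexity.
arXiv:2511.17227, 2025.

\end{thebibliography}

\appendix

\section{Deferred Proofs}\label{sec:appendix}

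\begin{proof}[Proof of Lemma~\ref{lem:uniform}]
This is a standard use of hypercontractivity.
By Fourier inversion, the probability in the lemma equals
$$4^{-|J|}\sum_{A,B\subseteq J}\chi_A(s)\chi_B(s')\,e_{A,B},\qquad\text{where }e_{A,B}=\E\big[\chi_A(G^J(X,Y))\,\chi_B(G^J(X,Y'))\big].$$
We have $e_{\emptyset,\emptyset}=1$.
For any other pair, let $S=A\cup B$ and $\ell=|S|\ge1$.
Then $e_{A,B}=\E[\varphi(Y,Y')]$, where
$$\varphi(y,y')=\sum_{\alpha\in[m]^S}\Pr[X_S=\alpha]\,(-1)^{\sum_{i\in A}y_{i,\alpha_i}+\sum_{i\in B}y'_{i,\alpha_i}}.$$
Distinct values $\alpha$ give distinct characters of the cube $\Y\times\Y$, each of degree at most $2\ell$.
By Parseval's identity and density,
$$\|\varphi\|_2^2=\sum_\alpha\Pr[X_S=\alpha]^2\le m^{-0.8\ell}\le n^{-16\ell}.$$

Let $q=4n^3$, and let $\rho$ be the density of $(Y,Y')$ with respect to the uniform distribution on $\Y\times\Y$.
Then $\|\rho\|_1=1$ and $\|\rho\|_\infty\le2^q$.
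Hence $\|\rho\|_{q/(q-1)}\le\|\rho\|_\infty^{1/q}\le2$.
H\"older's inequality and \eqref{eq:bonami} give
$$|e_{A,B}|\le2\|\varphi\|_q\le2q^\ell\|\varphi\|_2\le2(4n^{-5})^\ell.$$
At most $(3n)^\ell$ pairs have $|A\cup B|=\ell$.
The total relative error is therefore at most $2\sum_{\ell\ge1}(12n^{-4})^\ell\le48n^{-4}\le\varepsilon$.

For the last statement, take $s=z_J$ and sum over $s'$.
The equations on $\bar J$ hold everywhere on $R$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:partition}]
We remove the pieces one at a time.
Suppose the remaining set $W_{\ge j}$ is nonempty, and let $X\sim W_{\ge j}$.
Call $I\subseteq J$ \emph{heavy} if $\Pr[X_I=\alpha]\ge m^{-\delta|I|}$ for some $\alpha$.
The empty set is heavy.
Let $I_j$ be an inclusion-maximal heavy set, with value $\alpha_j$, and let $W_j=\{x\in W_{\ge j}:x_{I_j}=\alpha_j\}$.
The first two properties hold by this choice.
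If the third failed, some nonempty $I'\subseteq J\setminus I_j$ and some $\alpha'$ would satisfy $\Pr[X_{I'}=\alpha'\mid X_{I_j}=\alpha_j]>m^{-\delta|I'|}$.
Then $I_j\cup I'$ would be heavy, contrary to maximality.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:aw}]
Let $v=\lceil n/u\rceil$, and arrange the coordinates in a grid $[u]\times[v]$.
Fill the unused cells with a fixed pointer and an all-zero table.
Identify $[m]$ with $\{0,1\}^b$.
Choose a prime $P=O(n\log n)$ larger than both $n$ and $3u(b+1)$.

For each column $j\in[v]$, Alice interpolates a curve $A_j:\mathbb F_P\to\mathbb F_P^b$ of degree less than $u$ with $A_j(i)=x_{(i,j)}$ for $i\in[u]$.
Bob interpolates a polynomial $B_j(t,\xi)$, of degree less than $u$ in $t$ and multilinear in $\xi\in\mathbb F_P^b$, with $B_j(i,\xi)=y_{(i,j),\xi}$ for $i\in[u]$ and $\xi\in\{0,1\}^b$.
The polynomial
$$s(t)=\sum_{j\in[v]}B_j(t,A_j(t))$$
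has degree less than $u(b+1)$.
Moreover, $\sum_{i\in[u]}s(i)$ is the number of ones in $G^n(x,y)$ modulo $P$.
Since $P>n$, this sum vanishes exactly on the yes-inputs.

Merlin sends a polynomial $\tilde s$ of degree less than $u(b+1)$, which takes $O(u\log^2n)$ bits.
The players reject unless $\sum_{i\in[u]}\tilde s(i)=0$.
They then draw a random $t\in\mathbb F_P$.
Alice sends $A_1(t),\dots,A_v(t)$, which takes $O(v\log^2n)$ bits, and Bob announces whether $\tilde s(t)=s(t)$.

On a yes-input, the proof $\tilde s=s$ is always accepted.
On a no-input, any $\tilde s$ that passes the first test differs from $s$.
It is then accepted with probability at most $u(b+1)/P\le1/3$.
\end{proof}

\end{document}
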